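\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\ex}{\mathbf e}
\newcommand{\an}{\Sigma^{\mathrm{an}}}
\newcommand{\dist}{\operatorname{dist}}

\title[Minkowski bounds in the obstacle problem]{Minkowski bounds for the singular set in the analytic obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set in the classical obstacle problem with real-analytic right-hand side is the disjoint union of a closed analytic hypersurface and a closed $(n-2)$-rectifiable set of locally finite $(n-2)$-dimensional Minkowski content. For positive boundary data on a ball, the whole singular set has finite $\HH^{n-2}$ measure. The proof splits off the regular part of the solution and applies the program of \cite{nv} to what remains, as is done for harmonic maps in \cite{bd}.
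\end{abstract}

\maketitle

\section{Introduction}

The classical obstacle problem concerns solutions of
\begin{equation}\label{eq:obs}
\Delta u=f\chi_{\{u>0\}},\qquad u\geq0\qquad\text{in }\Omega\subset\R^n.
\end{equation}
Throughout, $f$ is positive and real-analytic, $K=\{u=0\}$ is the contact set, and $\partial K\cap\Omega$ is the free boundary. By work of Caffarelli \cite{c77,c98} and Kinderlehrer and Nirenberg \cite{kn}, the free boundary is an analytic hypersurface away from the closed set $\Sigma$ of singular points, where $K$ has density zero. The set $\Sigma$ can itself be a hypersurface, as $u=x_n^2/2$ shows, so we write
\[
\an:=\{x\in\Sigma: K\text{ is an analytic hypersurface near }x\},\qquad\mathcal S(u):=\Sigma\setminus\an.
\]
In the plane, Sakai \cite{sak91,sak93} proved by complex analysis that $\mathcal S(u)$ is locally finite. Here we settle the corresponding problem in higher dimensions, where counting measure is replaced by $\HH^{n-2}$. We denote by $B_r(E)$ the $r$-neighborhood of a set $E$.

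\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $u$ solve \eqref{eq:obs}. Then $\an$ and $\mathcal S(u)$ are both closed in $\Omega$, the set $\mathcal S(u)$ is countably $(n-2)$-rectifiable, and for every compact $\mathcal K\subset\Omega$,
\[
|B_r(\mathcal S(u)\cap\mathcal K)|\leq C(u,f,\mathcal K)\,r^2\qquad\text{for }0<r<1.
\]
In particular, $\HH^{n-2}(\mathcal S(u)\cap\mathcal K)<\infty$.
\end{theorem}

\begin{corollary}\label{cor:ball}
If $\Omega=B_1$, $u\in C(\overline{B_1})$ and $u>0$ on $\partial B_1$, then the whole singular set $\Sigma$ is $(n-2)$-rectifiable and $\HH^{n-2}(\Sigma)<\infty$.
\end{corollary}

\begin{remark}
The exponent is sharp, by Example \ref{ex:one}. Analyticity is necessary: for smooth $f$, any closed subset of a hyperplane is locally a singular set \cite{sch,fz}. The constant in Theorem \ref{thm:main} is not effective.
\end{remark}

Most earlier work in higher dimensions concerns the manifolds which cover $\Sigma$. Caffarelli's $C^1$ covering \cite{c98} was refined in \cite{mon,csv,fs,frs}. The closest result is due to Franceschini and Zato\'n \cite{fz}: for smooth $f$, outside an exceptional set of Hausdorff dimension at most $n-2$, $\Sigma$ lies locally in a $C^\infty$ hypersurface. This bounds the dimension of the exceptional set but not its measure, and it gives no bound below $n-1$ for the dimension of $\mathcal S(u)$. Generic regularity theorems \cite{frs,kim,hu} give stronger conclusions, but only for almost every member of a monotone family. For the thin obstacle problem, a Minkowski bound was proved by Focardi and Spadaro \cite{fos}.

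Our starting point is an idea of Breiner and Dees \cite{bd}. When a harmonic map into a building has a regular Euclidean factor, its tangent maps may see only that factor. They therefore discard it, and apply the arguments of Naber and Valtorta \cite{nv} and De Lellis, Marchese, Spadaro and Valtorta \cite{dmsv} to the remaining factor. The same masking occurs in \eqref{eq:obs}: at the most delicate singular points the blow-up is $x_n^2/2$, which says nothing about $\Sigma$. We split off an analytic part of $u$ and show that the remainder is close to an even solution of the thin obstacle problem.

There are three obstructions which have no counterpart in \cite{bd}. First, there is no product structure, and the regular part changes with the point and the scale, much as Almgren's center manifolds do. Second, the remainder might vanish to infinite order. We rule this out, unless it vanishes identically, by using the sign of $\Delta u-f$ as in Pringsheim's theorem on power series with positive coefficients. (Franceschini and Savin \cite{frsa} use the analogous sign to exclude frequencies in the thin obstacle problem.) Third, a measure bound must also count the points of lower strata which accumulate on the top stratum. At such points our errors are summable only down to a positive scale, below which we show that $\Sigma$ lies in a Lipschitz graph.

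\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} collects the known results that we use.
\item Section \ref{sec:split} gives motivating examples and constructs the splitting.
\item Section \ref{sec:results} states two local theorems and deduces Theorem \ref{thm:main}.
\item Section \ref{sec:infinite} treats points of infinite order.
\item Section \ref{sec:freq} builds an almost monotone frequency for the remainder, and Section \ref{sec:cone} relates it to cone splitting and mean flatness.
\item Section \ref{sec:cover} contains the covering argument.
\item Appendices \ref{app:pos} and \ref{app:pack} prove a coefficient estimate and a packing estimate.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $x=(x',x_n)$, $T=\{x_n=0\}$ and $r_i=2^{-i}$. Balls in $\R^{n-1}$ are denoted $D_t(\xi)$, and $Z_t(\xi)=\{z\in\R^n:|z'-\xi|\leq t\}$.

\subsection{Singular points}
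The following can be found in \cite{c98,mon}. The solution is locally $C^{1,1}$. For $y\in\Sigma$ let $\mathcal P_y$ be the set of nonnegative quadratic forms with Laplacian $f(y)$. There is $p_y\in\mathcal P_y$, depending continuously on $y$, such that
\begin{equation}\label{eq:caff}
u(y+x)=p_y(x)+o(|x|^2)\quad\text{locally uniformly in }y\in\Sigma.
\end{equation}
Let $\sigma(y)$ be the second largest eigenvalue of $D^2p_y$. The {\bf top stratum} is $\Sigma_{n-1}=\{\sigma=0\}$. {\bf Adapted coordinates at $y$} have origin $y$, and $e_n$ is an eigenvector for the largest eigenvalue. We write $T_y$ for the hyperplane $T$ in these coordinates.

With origin at $y$ and $p\in\mathcal P_y$, put
\[
M(r,p)=r^{-n-3}\int_{\partial B_r}(u-p)^2,\qquad W(r)=r^{-n-2}\int_{B_r}|\nabla(u-p)|^2-2M(r,p).
\]
Then $W$ is independent of $p$ and $W(0^+)=0$. The formulas of Weiss \cite{weiss} and Monneau \cite{mon} (cf. \cite[Section 2]{fs}) state that, with $C$ locally uniform in $y$,
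\begin{equation}\label{eq:wm}
W'(r)\geq2r^{-n-4}\int_{\partial B_r}(x\cdot\nabla u-2u)^2-C,\qquad\partial_rM(r,p)\geq\frac2rW(r)-C.
\end{equation}
In particular, $W\geq-Cr$ and $\partial_rM\geq-C$.

\subsection{The thin obstacle problem}
A {\bf thin solution} in a ball centered on $T$ is a continuous superharmonic function $v$ which is nonnegative on $T$ and harmonic off $T\cap\{v=0\}$. See \cite[Chapter 9]{psu} for the following facts. A thin solution lies below every superharmonic function which is nonnegative on $T$ and has larger boundary values. Its odd part in $x_n$ is harmonic, its even part is a thin solution, and $|v|$ is subharmonic. Bounded families are locally uniformly Lipschitz, and their limits are thin solutions.

For $y\in T$ let $\|v\|_{y,\rho}^2$ be the mean of $v^2$ on $\partial B_\rho(y)$. If $v\not\equiv0$ is even, this is positive, and the frequency $N(\rho)=\rho\,\partial_\rho\log\|v\|_{y,\rho}\geq0$ satisfies
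\begin{equation}\label{eq:freq}
N'(\rho)=\frac{2\int_{\partial B_\rho(y)}\big((z-y)\cdot\nabla v-N(\rho)v\big)^2}{\rho\int_{\partial B_\rho(y)}v^2}.
\end{equation}
Hence $\log\|v\|_{y,\rho}$ is a nondecreasing convex function of $\log\rho$.

\subsection{Analytic estimates}
If $F$ is holomorphic near a base point, $[F]_j$ denotes the supremum over the complex unit ball of the degree $j$ term of its Taylor series. There are dimensional constants $\vartheta\in(0,1)$, $L>10$ and $C$ with the following properties.
\begin{enumerate}
\item[(H1)] If $F$ is holomorphic with $|F|\leq1$ on $\{|\zeta|<1\}$, and $|F|\leq\delta$ at real points, then $|F|\leq\delta^\vartheta$ on $\{|\zeta|<1/4\}$. This is the two-constants theorem for $\tau\mapsto F(\operatorname{Re}\zeta+\tau\operatorname{Im}\zeta)$.
\item[(H2)] If $h$ is harmonic and even in $x_n$, $|h|\leq1$ in $B_{45}$, and $|h|\leq\delta$ on $T\cap B_{45}$, then $|h|\leq C\delta^\vartheta$ in $B_{20}$ \cite{arrv}.
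\item[(H3)] If $\Delta F=g$ in $B_L$ and $g$ is holomorphic on $\{|\zeta|<L\}$, then $F$ is holomorphic on $\{|\zeta|<10\}$ and bounded there by $C(\sup_{B_L}|F|+\sup_{|\zeta|<L}|g|)$.
\end{enumerate}

\subsection{The mean flatness}
For a measure $\lambda$ on $\R^n$, put
\[
D_\lambda(x,s)=\inf_Vs^{-n}\int_{B_s(x)}\dist(y,V)^2\,d\lambda(y),
\]
where $V$ ranges over affine $(n-2)$-planes.

\begin{theorem}[{\cite[Theorem 3.4]{nv}}]\label{thm:nv}
There are $\delta_R(n),C_R(n)>0$ with the following property. Let $B_{s_y/5}(y)$ be disjoint balls with $y\in B_1$ and $s_y\leq1$, and let $\lambda=\sum s_y^{n-2}\delta_y$. If
\[
\int_{B_\tau(x)}\int_0^\tau D_\lambda(z,s)\,\frac{ds}s\,d\lambda(z)\leq\delta_R^2\tau^{n-2}
\]
for all $B_\tau(x)\subset B_2$, then $\lambda(B_1)\leq C_R$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.3]{at}}]\label{thm:at}
Let $E$ be a Borel set with $\HH^{n-2}(E)<\infty$, and let $\lambda=\HH^{n-2}\llcorner E$. If $\int_0^1D_\lambda(x,s)\,ds/s<\infty$ for $\lambda$-a.e. $x$, then $E$ is $(n-2)$-rectifiable.
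\end{theorem}

\section{Splitting off the Regular Part}\label{sec:split}

\subsection{Motivating Examples}

\begin{example}\label{ex:one}
The function $u=x_n^2/2+\operatorname{Re}(x_1+ix_n)^4$ solves \eqref{eq:obs} with $f=1$ in $B_{1/4}$, and $\mathcal S(u)=\{x_1=x_n=0\}$. Every blow-up equals $x_n^2/2$ and has $n-1$ invariant directions. The correct number, $n-2$, is visible only in the quartic term.
\end{example}

\begin{example}
Let $u$ be the radial solution of $\Delta u=1$ with $u=|\nabla u|=0$ on $\partial B_1$. Then $\Sigma=\an=\partial B_1$, but $u-p_y$ has a nonzero cubic term recording the curvature of the sphere. Subtracting the blow-up therefore does not remove the whole regular part.
\end{example}

\subsection{Decay Near the Top Stratum}
For $y\in\Sigma_{n-1}$ the next lemma is due to Figalli and Serra \cite{fs}; see also \cite[Lemma 2.1]{fz}. We need it at all nearby singular points.

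\begin{lemma}\label{lem:decay}
Let $x_0\in\Sigma_{n-1}$ and $\varepsilon_0>0$. There are $\alpha\in(0,1)$ and $C$ such that, for $y\in\Sigma$ near $x_0$ and small $x$,
\[
|u(y+x)-p_y(x)|\leq\big(\varepsilon_0\sigma(y)+C|x|^\alpha\big)|x|^2.
\]
\end{lemma}

\begin{proof}
Write $M(r)=M(r,p_y)$. We claim that for some $c\in(0,1/2)$, whenever $|y-x_0|\leq c$, $r\leq c$ and $M(r)\geq\max(\varepsilon_0^2\sigma(y)^2,r/c)$, we have $M(r/2)\leq(1-c)M(r)$.

Otherwise there are counterexamples $y_k,t_k$ with $c\to0$. In adapted coordinates, put $p_k=p_{y_k}$, $D_k^2=M(t_k)$ and $w_k=(t_k^{-2}u(t_k\,\cdot)-p_k)/D_k$. Then $D_k\to0$ and $t_k=o(D_k^2)$. By \eqref{eq:wm}, $M(t_k/2)=(1+o(1))D_k^2$ and $W(t_k/2)=o(D_k^2)$. Hence a subsequence of $w_k$ converges weakly in $H^1(B_{1/2})$ to some $q\not\equiv0$, which is $2$-homogeneous by the first inequality in \eqref{eq:wm}.

The rescaled contact sets concentrate on $T$, so $-\Delta q$ is a nonnegative measure supported on $T$. Let $h=|x'|^2-(n-1)x_n^2$. For a radial cutoff $\phi$, homogeneity gives $\int q\,\Delta(\phi h)=0$. Since $h>0$ on $T\setminus\{0\}$, $q$ is a harmonic quadratic form.

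The forms $p_k|_T/D_k$ are bounded because $\sigma(y_k)\leq D_k/\varepsilon_0$. Taking traces in $u\geq0$ gives $p_k+D_kq\geq-o(D_k)|x'|^2$ on $T$. The coefficient of $x_n^2$ in $p_k+D_kq$ is bounded below and the mixed coefficients are $O(D_k)$. So $p_k+D_kq$ is within $o(D_k)$ of some $P_k\in\mathcal P_{y_k}$. Then $M(t_k/2,P_k)=o(D_k^2)$, and \eqref{eq:wm} gives $M(0^+,P_k)=o(D_k^2)$. This says that $p_k-P_k=o(D_k)$, contradicting $q\not\equiv0$.

The claim and the bound $M(r/2)\leq M(r)+Cr$ give $M(cr_i)\leq\varepsilon_0^2\sigma(y)^2+C(1-c)^i$ by induction. Finally, $\Delta|u-p_y|\geq-C|x|$, so this $L^2$ bound implies the pointwise one, after decreasing $\varepsilon_0$ by a dimensional factor.
\end{proof}

We fix a small $\varepsilon_0=\varepsilon_0(n)$, as required by the next proof, and the corresponding $\alpha$.

\begin{lemma}\label{lem:lip}
Let $x\in\Sigma$ be near $x_0\in\Sigma_{n-1}$, let $r$ be small, and let $z\in\Sigma\cap B_r(x)$.
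\begin{enumerate}
\item[(a)] $|D^2p_z-D^2p_x|\leq C(n)\varepsilon_0\sigma(x)+Cr^\alpha$, and $\sigma(z)\leq2\sigma(x)+Cr^\alpha$.
\item[(b)] If $\sigma(x)>r^{\alpha/2}$, then $\Sigma\cap B_r(x)$ lies in a $1$-Lipschitz graph over an $(n-2)$-plane.
\end{enumerate}
The conclusion of (b) also holds at any $x\in\Sigma\setminus\Sigma_{n-1}$, for $r$ small depending on $x$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:decay} bounds the quadratic polynomial $p_z(\cdot-z)-p_x(\cdot-x)$ on $B_r(x)$. This bounds its Hessian by $C(n)\varepsilon_0(\sigma(x)+\sigma(z))+Cr^\alpha$, and (a) follows by absorbing $\sigma(z)$.

For (b), take $z,\tilde z\in\Sigma\cap B_r(x)$. Since $u(\tilde z)=0$, Lemma \ref{lem:decay} at $z$ and (a) give $p_x(\tilde z-z)\leq C(n)\varepsilon_0\sigma(x)|\tilde z-z|^2$. So the projection of $\tilde z-z$ to the span of the two top eigenvectors of $D^2p_x$ has length at most $|\tilde z-z|/2$. The last assertion follows in the same way from \eqref{eq:caff}.
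\end{proof}

\subsection{The Splitting}
Let $G=c_n|x|^{2-n}$ satisfy $-\Delta G=\delta_0$, and continue it to complex arguments as $c_n(\zeta\cdot\zeta)^{(2-n)/2}$. For a solution defined near $\overline{B_L}$, put
\[
\mu=f\chi_{K\cap B_L}\,dx,\qquad U=u-G*\mu,\qquad m(x')=\min_{|x_n|\leq1}u(x',x_n).
\]
Thus $\Delta U=f$ in $B_L$. The {\bf excess} at $\xi\in\R^{n-1}$ and scale $t$ is
\[
\ex(\xi,t)=b(\xi,t)+t^{-2}\sup_{D_t(\xi)}m,\qquad\text{where }b(\xi,t)=t^{-n}\mu(Z_t(\xi)).
\]

\begin{definition}
A pair $(\xi,\rho)$ with $|\xi|\leq1$ and $0<\rho\leq1$ is {\bf $\eta$-admissible} if
\begin{enumerate}
\item[(A1)] $\frac12\leq f\leq2$ and $|u-x_n^2/2|\leq\eta^2/4$ in $B_L$;
\item[(A2)] $U$ is holomorphic on $\{|\zeta|<10\}$, with $|U-\zeta_n^2/2|\leq\eta$;
\item[(A3)] $\int\max(|z'-\xi|,\rho)^{-n}\,d\mu(z)\leq\eta$.
\end{enumerate}
\end{definition}

Given $x_0\in\Sigma_{n-1}$, we replace $u$ by $u(x_0+t\,\cdot)/(f(x_0)t^2)$ with $t$ small. By \eqref{eq:caff} and (H3), conditions (A1) and (A2) then hold in adapted coordinates at every singular point $y$ close to $x_0$. Moreover, Lemma \ref{lem:decay} gives, in these coordinates,
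\begin{equation}\label{eq:norm}
|u-f(y)x_n^2/2|\leq\big(2\sigma(y)+\eta'|x|^\alpha\big)|x|^2\quad\text{in }B_L,
\end{equation}
with $\eta'$ as small as we wish. We always assume this normalization. It implies
\begin{equation}\label{eq:bnorm}
\ex(0,t)\leq C\big(\sigma(y)+\eta't^\alpha\big)^{1/2}.
\end{equation}

\begin{definition}
A point $x_0\in\Sigma_{n-1}$ has {\bf infinite order} if, in adapted coordinates, $\ex(0,t)=O(t^j)$ as $t\to0$ for every $j$. Otherwise it has {\bf finite order}.
\end{definition}

At center $\xi$ and scale $t$ we split
\[
u=U_t+V_t,\qquad V_t=G*(\mu\llcorner Z_t(\xi)),
\]
and regard $U_t$ as the regular part. For $\varepsilon\in(0,1/10]$, let $\Omega_t$ be the set of $\zeta'\in\C^{n-1}$ with $|\zeta'|<t$ and
\[
|(s\zeta'-z')\cdot(s\zeta'-z')|>\varepsilon^2|z'|^2\quad\text{for all }s\in[0,1]\text{ and all real }z'\text{ with }|z'|\geq t.
\]
This set is open, star-shaped and increasing in $t$. It contains $\{|\zeta'|<t/4\}$. It also contains $\tau\omega$ for every real unit vector $\omega$ and complex $|\tau|<(1-\varepsilon)t$, because $|(\tau\omega-z')\cdot(\tau\omega-z')|\geq(|z'|-|\tau|)^2$.

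\begin{lemma}\label{lem:split}
Given $\varepsilon$ and $0<\kappa\leq\varepsilon/256$, there is $\eta>0$ with the following property. Let $(\xi,\rho)$ be $\eta$-admissible, let $\xi_n$ minimize $u(\xi,\cdot)$ on $[-1,1]$, and let $\rho\leq t\leq t'\leq1$. Write $Z_t=Z_t(\xi)$.
\begin{enumerate}
\item[(a)] If $z\in\operatorname{supp}\mu$, or if $|z'|\leq2$ and $z_n$ minimizes $u(z',\cdot)$ on $[-1,1]$, then $|z_n-\xi_n|\leq\kappa\max(|z'-\xi|,\rho)$.
\item[(b)] $U_t$ is holomorphic on $(\xi+\Omega_t)\times\{|\zeta_n-\xi_n|<\varepsilon t/4\}$, with $|D^2U_t-e_n\otimes e_n|\leq\kappa$. The zero set of $\partial_nU_t$ is the graph of a holomorphic function $g_t$ with $|g_t-\xi_n|\leq\kappa t$. The function $m_t(\zeta')=U_t(\zeta',g_t(\zeta'))$ satisfies $|D^2m_t|\leq1$.
\item[(c)] For $x'\in D_{t/4}(\xi)$,
\[
0\leq m(x')-m_t(x')\leq V_t(x',g_t(x'))\leq C\mu(Z_t)^{2/n},
\]
and each minimizer $x_n$ of $u(x',\cdot)$ satisfies $|x_n-g_t(x')|\leq C\mu(Z_t)^{1/n}$.
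\item[(d)] If $t'\leq32t$, then $|g_t-g_{t'}|\leq C_\varepsilon t^{1-n}\mu(Z_{t'}\setminus Z_t)$ on $\xi+\Omega_t$.
\item[(e)] Put $G_z(\zeta')=G\big((\zeta',g_{|z'-\xi|}(\zeta'))-z\big)$. On $\xi+\Omega_t$,
\begin{equation}\label{eq:tele}
m_t=m_{t'}+\int_{Z_{t'}\setminus Z_t}G_z\,d\mu(z).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By rearrangement,
\begin{equation}\label{eq:rearr}
0\leq V_t\leq C\mu(Z_t)^{2/n},\qquad|\nabla V_t|\leq C\mu(Z_t)^{1/n},
\end{equation}
and (A3) gives $\mu(Z_t)\leq\eta t^n$ for all $t\geq\rho$.

(a) By (A1), $|z_n|,|\xi_n|\leq\eta$, so we may assume $|z'-\xi|<1$. Put $x=(\xi,\xi_n)$ and $r=\max(|z-x|,\rho)$. We have $\partial_nu(z)=\partial_nu(x)=0$ and $|\nabla V_{2r}|\leq C\eta^{1/n}r$. By (A2) and (A3), $|D^2U_{2r}-e_n\otimes e_n|\leq C\eta$ on the segment $[x,z]$. Hence $|z_n-\xi_n|\leq C\eta^{1/n}r$, which gives (a).

(b) Let $z\in\operatorname{supp}\mu$ with $r=|z'-\xi|>t$. On the stated domain, (a) gives $|\zeta_n-z_n|\leq\varepsilon r/2$, and so $|(\zeta-z)\cdot(\zeta-z)|\geq\varepsilon^2r^2/2$. The domain is star-shaped, so $G(\zeta-z)$ is holomorphic on it, with derivatives of order $j$ bounded by $C_{\varepsilon,j}r^{2-n-j}$. Integrating in $z$ gives $|D^2U_t-e_n\otimes e_n|\leq C_\varepsilon\eta$. Also $\partial_nU_t(x)=-\partial_nV_t(x)=O(\eta^{1/n}t)$. Thus $|\partial_nU_t-(\zeta_n-\xi_n)|\leq C_\varepsilon\eta^{1/n}t$, and Rouch\'e's theorem produces $g_t$. The bound on $D^2m_t$ follows by differentiating.

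(c) By (a), minimizers lie in the domain of (b), where $U_t(x',\cdot)$ is uniformly convex with minimum $m_t(x')$. Since $u\geq U_t$, we get $m\geq m_t$. Evaluating $u$ at $(x',g_t(x'))$ gives the upper bound. At a minimizer $\partial_nU_t=-\partial_nV_t$, so the last claim follows from \eqref{eq:rearr}.

(d) The point $(\zeta',g_{t'}(\zeta'))$ lies in the domain of $U_t$, and there $|\partial_nU_t|=|\partial_n(U_t-U_{t'})|\leq C_\varepsilon t^{1-n}\mu(Z_{t'}\setminus Z_t)$. Now use (b).

(e) Let $t\leq s<s'\leq t'$ with $s'-s$ small, and allow constants to depend on $t$. Then $\mu(Z_{s'}\setminus Z_s)=O(s'-s)$, so $g_s-g_{s'}=O(s'-s)$ by (d). Since $g_s$ is a critical point of $U_s(\zeta',\cdot)$,
\[
m_s-m_{s'}=(U_s-U_{s'})(\zeta',g_{s'})+O((s'-s)^2)=\int_{Z_{s'}\setminus Z_s}G_z\,d\mu+O((s'-s)^2).
\]
Sum over a partition of $[t,t']$ and let its mesh tend to zero.
\end{proof}

With base point $\xi$ and $r=|z'-\xi|$, Cauchy's estimates give
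\begin{equation}\label{eq:coef}
[G_z]_j\leq Cr^{2-n}(4/r)^j\quad(j\geq0),\qquad[m_t]_j\leq Ct^2(4/t)^j\quad(j\geq2),
\end{equation}
with dimensional constants.

\section{Local and Global Results}\label{sec:results}

\subsection{Local Results}

\begin{theorem}\label{thm:inf}
If $x_0\in\Sigma_{n-1}$ has infinite order, then $x_0\in\an$.
\end{theorem}

\begin{theorem}\label{thm:fin}
Suppose that $x_0\in\Sigma_{n-1}$ has finite order. There are $r_*,C>0$ such that $F=\Sigma\cap\overline{B_{r_*}(x_0)}$ has the following properties. For $x\in F$ and $0<r\leq t\leq1$, the set $F\cap B_t(x)$ can be covered by $C(t/r)^{n-2}$ balls of radius $r$. Moreover, $F\cap\Sigma_{n-1}$ is $(n-2)$-rectifiable.
\end{theorem}

\subsection{Proofs of the Global Results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By definition, $\an$ is open in $\Sigma$. Let $x_0\in\mathcal S(u)$. By Theorem \ref{thm:inf}, either $x_0\notin\Sigma_{n-1}$ or $x_0$ has finite order. By Lemma \ref{lem:lip} or Theorem \ref{thm:fin}, respectively, a neighborhood of $x_0$ in $\Sigma$ can be covered by $Cr^{2-n}$ balls of radius $r$, for every $r<1$. Such a neighborhood contains no hypersurface, so $\mathcal S(u)$ is also open in $\Sigma$. Hence both sets are closed, and the Minkowski bound follows by compactness. Rectifiability follows from Lemma \ref{lem:lip} off the top stratum and from Theorem \ref{thm:fin} on it.
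\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ball}]
Here $K$ is a compact subset of $B_1$. If $\an$ were nonempty, one of its components would be a compact hypersurface, bounding a domain in $B_1$. The subharmonic function $u\geq0$ would vanish on this domain. This is impossible, since $u>0$ on both sides of $\an$. Thus $\Sigma=\mathcal S(u)$.
\end{proof}

\section{Points of Infinite Order}\label{sec:infinite}

Adding a variable on which $u$ does not depend preserves the hypothesis and the conclusion of Theorem \ref{thm:inf}. In this section we may therefore assume that $n$ is odd.

\subsection{Propagation of Smallness}
For $F$ analytic near $0\in\R^{n-1}$, let $\mathcal A_kF$ be the mean over the real unit sphere of the degree $2k$ term of its Taylor series. The following lemma is proved in Appendix \ref{app:pos}.

\begin{lemma}\label{lem:pos}
There are dimensional constants $\kappa_0,c_0>0$ with the following property. Let $g$ be holomorphic on $\{|\zeta'|<8\}$, real at real points, with $|g|\leq\kappa_0$. Then for every real unit vector $z'$ and every $k\geq1$,
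\[
\mathcal A_k\,G\big(x'-z',\,g(x')-g(z')\big)\geq c_0/k.
\]
\end{lemma}

In the next statement, it is essential that $R$ does not depend on $J$.

\begin{proposition}\label{prop:prop}
There is $R=R(n)$ such that for every $J\geq1$ there are $\eta,A_0>0$ with the following property. Let $(\xi,\rho)$ be $\eta$-admissible, $\rho\leq s\leq1/R$, and $A_0\leq A\leq P\leq JA$. If
\[
b(\xi,t)\leq\exp(-A)\ \text{ for }\rho\leq t\leq Rs,\qquad\ex(\xi,\rho)\leq\Big(\frac\rho{Rs}\Big)^{RP},
\]
then $\ex(\xi,s)\leq\exp(-P)$.
\end{proposition}

\begin{proof}
Take $R=\max(2^{16},2n^2/\vartheta)$, $k=\lceil nP\rceil\leq2nJA$ and $\varepsilon=1/(20n^2J)$. Then
\begin{equation}\label{eq:loss}
(1-2\varepsilon)^{-2k}\leq\exp(5\varepsilon k)\leq\exp(A/2n).
\end{equation}
Choose $\eta$ so that Lemma \ref{lem:split} holds with $\kappa=\min(\varepsilon/256,\kappa_0/32)$. The conclusions of that lemma are scale invariant, so we may assume $(\xi,\xi_n)=0$ and $s=2^{-11}$. The bound on $b$ then holds for $\rho\leq t\leq32$.

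Let $z\in\operatorname{supp}\mu$ with $\rho<r=|z'|\leq1$. We compare $G_z$ with
\[
\widetilde G_z(\zeta')=G\big(\zeta'-z',\,g_{32r}(\zeta')-g_{32r}(z')\big).
\]
Lemma \ref{lem:pos} and scaling give $\mathcal A_k\widetilde G_z\geq c_0r^{2-n-2k}/k$. On the discs $\{\tau\omega:|\tau|\leq(1-2\varepsilon)r\}$, the last arguments of $G$ in $G_z$ and $\widetilde G_z$ are at most $\varepsilon r/4$. They differ by at most $C_\varepsilon r\exp(-A/n)$, by Lemma \ref{lem:split}(c),(d). Cauchy's estimate in $\tau$ and \eqref{eq:loss} give, for $A_0$ large,
\[
\mathcal A_kG_z\geq r^{2-n-2k}\Big(\frac{c_0}k-C_\varepsilon\exp(-A/2n)\Big)\geq\frac{c_0}{2k}\,r^{2-n-2k}.
\]

By Lemma \ref{lem:split}(c), $|m_\rho|\leq C\ex(0,\rho)^{2/n}\rho^2$ on $D_{\rho/4}$. By Lemma \ref{lem:split}(b), it follows that $|m_\rho|\leq C\rho^2$ on the complex ball of the same radius. Our choice of $R$ gives $\ex(0,\rho)^{2\vartheta/n}\leq\rho^{2k}$, so (H1) yields
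\[
[m_\rho]_j\leq C16^j\rho^{2k-j}\qquad(j\geq0).
\]
Now apply $\mathcal A_k$ to \eqref{eq:tele} with $t=\rho$ and $t'=1$. Since the integrand is positive,
\[
I:=\int_{Z_1\setminus Z_\rho}|z'|^{2-n-2k}\,d\mu\leq Ck\big([m_\rho]_{2k}+[m_1]_{2k}\big)\leq C17^{2k}.
\]

Put $t=32s=1/64$. Then $\mu(Z_t)\leq\rho^{2k}+t^{2k}I\leq C4^{-k}$. For $j\leq2k$, \eqref{eq:tele} and \eqref{eq:coef} give
\[
[m_t]_js^j\leq C(16s)^j\rho^{2k-j}+C\int_{Z_t\setminus Z_\rho}\Big(\frac t{|z'|}\Big)^j|z'|^{2-n}\,d\mu\leq Ct^{2k}(1+I)\leq C4^{-k}.
\]
For $j>2k$, \eqref{eq:coef} gives $[m_t]_js^j\leq C8^{-j}$. Hence $|m_t|\leq Ck4^{-k}$ on $D_s$. By Lemma \ref{lem:split}(c), $\ex(0,s)\leq Ck4^{-2k/n}$, which is at most $\exp(-k/n)$ when $A_0$ is large.
\end{proof}

\subsection{A Minimum Principle}

\begin{proof}[Proof of Theorem \ref{thm:inf}]
Use adapted coordinates at $x_0$, and put $\varphi=-\log\ex$. Fix
\[
q=4R\log(2R),\qquad R'=2R+2,\qquad J=16q^{R'},
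\]
and the corresponding $\eta,A_0$. Let $A$ be a large constant. By \eqref{eq:bnorm}, we may assume that $\sup_{t\leq1}\ex(0,t)$ and $\int|z'|^{-n}d\mu$ are as small as we need.

It suffices to show that $\ex(0,t)=0$ for some $t>0$. In that case $\Delta u=f$ near $0$, so $u$ is analytic there. Since $m=0$, the set $K$ is then the analytic graph $\{\partial_nu=0\}$. Suppose, to the contrary, that $\varphi(0,t)$ is finite for all $t$.

\begin{claim}\label{claim:origin}
For $s\leq1/R$, we have $\varphi(0,s)\geq\frac J2\varphi(0,Rs)$.
\end{claim}

\begin{proof}
Let $\varphi^*(s)=\inf_{t\leq s}\varphi(0,t)$. Apply Proposition \ref{prop:prop} at each scale $s'\leq s$, with $\varphi^*(Rs)$ in place of $A$ and $P=J\varphi^*(Rs)$. Its last hypothesis holds for small $\rho$ because the order is infinite. We obtain $\varphi^*(s)\geq J\varphi^*(Rs)$. In particular, the infimum defining $\varphi^*(Rs)$ may be taken over $[s,Rs]$. On this interval $\varphi(0,t)\geq\varphi(0,Rs)-n\log R\geq\frac12\varphi(0,Rs)$.
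\end{proof}

Put $s_j=2^{-j}/(20R)$ and $d_j=(2R+4)(s_0+s_j)$. We show by induction that
\begin{equation}\label{eq:ind}
\varphi(\xi,s_j)\geq2^jA\qquad\text{for }|\xi|\leq d_j.
\end{equation}
Letting $j\to\infty$ in \eqref{eq:ind} shows that $m$ and $\mu$ vanish near $0$, which is the desired contradiction.

The case $j=0$ follows from the smallness of $\ex(0,1)$. Assume \eqref{eq:ind} up to $j$, and put $s=s_{j+1}$ and $A_*=2^{j-1}A$. For $|\xi|\leq d_j$ we have $\varphi(\xi,s)\geq A_*$. The pair $(\xi,s)$ is $\eta$-admissible, because
\[
\int\max(|z'-\xi|,s)^{-n}d\mu\leq C\int|z'|^{-n}d\mu+C\sum_{i\leq j}\exp(-2^iA).
\]
Let $\psi(\xi)=\varphi(\xi,s)q^{|\xi|/s}$ on $\{|\xi|\leq d_j\}$. We claim that
\begin{equation}\label{eq:min}
\inf\psi\geq A_*q^{d_j/s-R'}.
\end{equation}
Since $d_j-d_{j+1}\geq(R'+1)s$ and $q\geq4$, this implies \eqref{eq:ind} for $j+1$.

If \eqref{eq:min} fails, choose $\xi$ at which $\psi$ is less than the right-hand side and at most $2\inf\psi$. Then $|\xi|<d_j-R's$. Put
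\[
P=\varphi(\xi,s),\qquad A'=\tfrac14\max(Pq^{-R'},2A_*),
\]
so that $A'\leq2P\leq JA'/2$. For $|\tilde\xi-\xi|\leq R's$ we have $\varphi(\tilde\xi,s)\geq2A'$. Covering larger discs by discs of radius $s$, we get
\[
\varphi(\xi_1,t)\geq A'\qquad\text{whenever }|\xi_1-\xi|\leq s\text{ and }s\leq t\leq2Rs.
\]
If $|\xi|<s$, take $\xi_1=0$. Claim \ref{claim:origin} gives $\varphi(\xi_1,2s)\geq JA'/2\geq2P$. If $|\xi|\geq s$, take $\xi_1=\xi-s\xi/|\xi|$. Then $\varphi(\xi_1,s)\geq qP/2=2RP\log(2R)$, and Proposition \ref{prop:prop}, with inner scale $s$ and target scale $2s$, again gives $\varphi(\xi_1,2s)\geq2P$. In both cases $D_s(\xi)\subset D_{2s}(\xi_1)$, so $P\geq2P-n\log2$. This is false for large $A$, which proves \eqref{eq:min}.
\end{proof}

\section{The Frequency of the Remainder}\label{sec:freq}

From now on $n\geq3$ is arbitrary and $x_0\in\Sigma_{n-1}$ has finite order. We use Lemma \ref{lem:split} with $\varepsilon=1/10$, $\kappa=\varepsilon/256$ and $\xi=0$, in adapted coordinates at a singular point $y$ near $x_0$.

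Let $\beta\in(0,\alpha]$ be a parameter, to be fixed in Proposition \ref{prop:freq}. An index $i$ is {\bf tame} for $y$ if $\sigma(y)\leq r_i^\beta$. In that case \eqref{eq:bnorm} bounds the integral in (A3), with $\rho=r_i$, by $C(i+1)\sqrt{\sigma(y)}+C\sqrt{\eta'}/\alpha$, and $r_i\geq\sigma(y)^{1/\beta}$. So $(0,r_i)$ is admissible once $y$ is close enough to $x_0$. For an integer $\Lambda\geq3$ put
\[
E_i(y)=r_i^2\,\ex(0,r_i),\qquad\delta_i(y)=\max\Big(r_i^\Lambda,\ \max_{0\leq l\leq i}2^{-\Lambda(i-l)}E_l(y)\Big).
\]
Then $2^{-\Lambda}\delta_i\leq\delta_{i+1}\leq C\delta_i$ and $r_i^\Lambda\leq\delta_i\leq Cr_i^2$.

\subsection{Models}

\begin{lemma}\label{lem:model}
For each large tame $i$ there is an even thin solution $v=v_{y,i}$ in $B_{100r}(y)$, where $r=r_i$, with the following properties for every $\Lambda$. Write $\delta=\delta_i(y)$ and $\omega=C(n)r^{\beta/2n}$.
\begin{enumerate}
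\item[(M1)] $|v|+r|\nabla v|\leq C\delta$.
\item[(M2)] $|u-v-\widetilde U|\leq C\delta\omega$ for some solution of $\Delta\widetilde U=f$ in $B_{100r}(y)$.
\item[(M3)] If $2\omega r\leq\varrho\leq r$, $z\in B_{100r}(y)$ and $\dist(z,T_y)\leq\varrho/2$, then
\[
\Big|v(z)-\min_{\overline{B_\varrho(z)}}u\Big|\leq C\delta\varrho/r.
\]
\item[(M4)] $E_i(y)\leq C\big(\|v\|_{y,4r}+\delta\omega\big)$.
\end{enumerate}
The constants $C$ depend only on $n$ and $\Lambda$. We call $v_{y,i}$ the {\bf model} at $(y,i)$.
\end{lemma}

\begin{proof}
Let $s=C_nr$ with $C_n$ a large dimensional constant, and let $B=B_{800r}$. By \eqref{eq:norm}, over $D_s$ the minimizers of $u(x',\cdot)$ satisfy $|x_n|\leq Cs^{1+\beta/2}$, and $\mu(Z_s)\leq Cs^{n+\beta/2}$. By Lemma \ref{lem:split}(c), both $K\cap B$ and the graph of $g_s$ over $D_{s/4}$ lie in the slab $\{|x_n|\leq\omega r\}$.

We first bound $m_s$. We have $\mu(Z_t)\leq Ct^{n-2}\delta(t/r)^\Lambda$ for $r\leq t\leq1$. So \eqref{eq:tele} with $t'=1$ and \eqref{eq:coef} give $[m_s]_j\leq C\delta(4/s)^j$ for $j>\Lambda$. Thus on $\{|\zeta'|<s/8\}$, the function $m_s$ is within $C\delta$ of a polynomial of degree at most $\Lambda$. By Lemma \ref{lem:split}(c) and Fubini's theorem, the mean of $|m_s|$ over $D_{s/8}$ is at most $\sup_{D_s}m+Cs^{2-n}\mu(Z_s)\leq C\delta$. This bounds the polynomial, so $|m_s|\leq C\delta$ on $\{|\zeta'|<s/8\}$.

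For $C_n$ large, the even harmonic extension
\[
H(x)=\sum_{l\geq0}\frac{(-1)^lx_n^{2l}}{(2l)!}\Delta_{x'}^lm_s(x')
\]
converges in $B$, with $|H|+r|\nabla H|\leq C\delta$. Put $w=V_s+H=u-(U_s-H)$. Since $U_s(x)\geq m_s(x')$, with equality on the graph of $g_s$,
\begin{equation}\label{eq:UH}
U_s-H\geq-C\delta\big(\omega+|x_n|/r\big)\ \text{ in }B,\qquad|U_s-H|\leq C\delta\omega\ \text{ on the graph}.
\end{equation}
Therefore $w\leq C\delta\omega$ on $K\cap B$, and $w\geq-C\delta\omega$ on the graph. Also, $w$ is superharmonic, harmonic off $K$, and at least $-C\delta$. The function $(w-C\delta\omega)_+$ is subharmonic with mean at most $C\delta$ over $B$, so $|w|\leq C\delta$ in $B_{700r}$.

Next we claim that
\begin{equation}\label{eq:barrier}
w\geq-C\delta\big(\omega+|x_n|/r\big)\quad\text{in }\overline{B_{400r}}.
\end{equation}
Let $c=1/(6n)$. By symmetry, it suffices to consider a point $a$ with $g_s(a')<a_n\leq cr$. Put $t=x_n+\omega r$. On the region $\{|x'-a'|<r,\ g_s(x')<x_n<2cr\}$, the harmonic function
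\[
\frac tr+\frac{|x'-a'|^2-(n-1)t^2}{r^2}
\]
is nonnegative. It is at least $c$ on the top and the side of this region. The minimum principle gives \eqref{eq:barrier} at $a$.

Let $\bar v$ be the thin solution in $B_{400r}$ with boundary values $w+c_1$, where $c_1\geq0$ is the least constant making these nonnegative on $T$. By \eqref{eq:barrier}, $c_1\leq C\delta\omega$, and comparison gives $\bar v\leq w+C\delta\omega$. The minimum principle in each half ball shows that $\bar v$ also satisfies \eqref{eq:barrier}. So $w-\bar v\leq C\delta\omega$ on $K$. As $w-\bar v$ is subharmonic off $K$ and nonpositive on the boundary, we conclude that
\[
|w-\bar v|\leq C\delta\omega\quad\text{in }B_{400r}.
\]

Let $v$ be the even part of $\bar v$. Its construction does not involve $\Lambda$. The Lipschitz estimate for $\bar v$ gives (M1), and (M2) holds with $\widetilde U=U_s-H+\bar v-v$. For (M3), write $u=w+(U_s-H)$. The first part of \eqref{eq:UH} gives $u\geq v(z',0)-C\delta\varrho/r$ on $\overline{B_\varrho(z)}$. The second gives $u\leq v(z',0)+C\delta\omega$ at the point $(z',g_s(z'))$ of this ball. The latter inequality also bounds $\sup_{D_r}m$. Testing (M2) with the Laplacian of a cutoff gives $r^{2-n}\mu(Z_r)\leq C(\sup_{B_{2r}}|v|+\delta\omega)$. Since $|v|$ is subharmonic, (M4) follows.
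\end{proof}

Put $\gamma=\vartheta\beta/2n$. Although the regular parts at different points and scales differ, the models agree.

\begin{lemma}\label{lem:consist}
Let $i$ be large and tame for $x$ and $y$, with $|x-y|\leq r_i$, and let $i-4\leq l\leq i$. Then
\[
|v_{x,i}-v_{y,l}|\leq C\big(\delta_i(x)+\delta_i(y)\big)r_i^\gamma\quad\text{in }B_{20r_i}(x).
\]
\end{lemma}

\begin{proof}
Write $r=r_i$ and $\delta=\delta_i(x)+\delta_i(y)$. By Lemma \ref{lem:lip}(a), the angle between $T_x$ and $T_y$ is at most $Cr^\beta$. Since $y\in K$, we also have $\dist(y,T_x)\leq\omega r$. By (M1) and (M2), the difference of the models is within $C\delta\omega$ of a harmonic function $h$ in $B_{99r}(x)$, and $|h|\leq C\delta$. By (M3) with $\varrho=C\omega r$, we have $|h|\leq C\delta\omega$ on $T_x\cap B_{45r}(x)$. Each model is even about its own hyperplane and Lipschitz, so the odd part of $h$ about $T_x$ is at most $C\delta\omega$ in $B_{45r}(x)$. Now apply (H2) to the even part.
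\end{proof}

\subsection{Almost Monotonicity}
Define
\[
h_i(y)=\|v_{y,i}\|_{y,r_i},\qquad\nu_i(y)=\log_2\frac{h_{i-1}(y)}{h_i(y)}.
\]
Lemmas \ref{lem:model} and \ref{lem:consist} give, for $i-4\leq l\leq i$,
\begin{equation}\label{eq:h}
\big|\|v_{y,i}\|_{y,r_l}-h_l\big|\leq C\delta_ir_i^\gamma,\qquad h_i\leq C\delta_i,\qquad E_i\leq C\big(h_{i-2}+\delta_ir_i^\gamma\big).
\end{equation}

\begin{proposition}\label{prop:freq}
There are $\Lambda,\beta,j,r_*$ such that the following holds for every $y\in F:=\Sigma\cap\overline{B_{r_*}(x_0)}$ and every $i\geq j$ which is tame for $y$.
\begin{enumerate}
\item[(a)] $\delta_i\leq Ch_i$ and $-Cr_i^\gamma\leq\nu_i\leq\Lambda$.
\item[(b)] If $i+1$ is tame, then $\nu_{i+1}\leq\nu_i+Cr_i^\gamma$.
\item[(c)] If $i$ is large and $\sigma(y)\leq r_i^{\alpha/4}$, then $\nu_i\geq3/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $x_0$ has finite order, $2^{\Lambda_0i}E_i(x_0)$ is unbounded for some $\Lambda_0\geq3$. Computing $\delta$ with $\Lambda_0$, there are therefore arbitrarily large $i$ with $\delta_i(x_0)=E_i(x_0)$. For such an $i$, continuity of $E_0,\dots,E_i$ at $x_0$ gives $\delta_i(y)\leq2E_i(y)$ for $y\in\Sigma$ near $x_0$. Put $j=i-2$. If $j$ is large, \eqref{eq:h} gives
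\[
\delta_j\leq C_0h_j,\qquad h_{j-1}\leq C_0h_j,
\]
where $C_0$ depends only on $n$ and $\Lambda_0$. Fix an integer $\Lambda\geq\Lambda_0+\log_2C_0+1$, then $\beta=\alpha/(20\Lambda)$, then a large $j$ as above, and finally $r_*$. From now on $\delta$ is computed with $\Lambda$, which only decreases it.

Suppose that $\nu_l\leq\Lambda$ for $j\leq l\leq i$. Then $h_l\leq2^{\Lambda(i-l)}h_i$ for $j-1\leq l\leq i$. We have
\[
\delta_i=\max\Big(2^{-\Lambda(i-j)}\delta_j,\ \max_{j<l\leq i}2^{-\Lambda(i-l)}E_l\Big),
\]
so the last inequality in \eqref{eq:h} gives $\delta_i\leq Ch_i+Cr_j^\gamma\delta_i$. Hence $\delta_i\leq Ch_i$, with $C$ independent of $i$ and $j$. Since $\|v_{y,i}\|_{y,\rho}$ is nondecreasing in $\rho$, \eqref{eq:h} also gives $\nu_i\geq-Cr_i^\gamma$.

If $i+1$ is tame, logarithmic convexity for $v_{y,i+1}$ gives
\[
(h_i-\epsilon)^2\leq(h_{i+1}+\epsilon)(h_{i-1}+\epsilon),\qquad\epsilon=Ch_ir_i^\gamma.
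\]
As $h_i/2\leq h_{i-1}\leq2^\Lambda h_i$, this implies (b). We have $\nu_j\leq\Lambda-1$, and the errors in (b) sum to less than $1$ for large $j$. So $\nu_{i+1}\leq\Lambda$, and (a) and (b) follow by induction.

In (c), the index $i'=5\Lambda i$ is tame. If $\nu_i<3/2$, then $\nu_l\leq7/4$ for $i\leq l\leq i'$, and therefore
\[
Cr_{i'}^2\geq h_{i'}\geq h_i\,r_{i'}^{7/4}\geq cr_i^\Lambda r_{i'}^{7/4}.
\]
Since $r_{i'}^{1/4}=r_i^{5\Lambda/4}$, this is false for large $i$.
\end{proof}

For $y\in F$ and $i\geq j$, define
\[
\Theta_i(y)=\nu_i(y)+C_1r_i^\gamma\ \text{ if $i$ is tame for $y$},\qquad\Theta_i(y)=0\ \text{ otherwise}.
\]
For $C_1$ large, $\Theta_i(y)$ is nonnegative, bounded, and nonincreasing in $i$. If $i\geq j+3$ is large and tame and $N$ is the frequency of $v_{y,i}$ at $y$, then \eqref{eq:h} gives $N(8r_i)\leq\nu_{i-3}+Cr_i^\gamma$ and $N(2r_i)\geq\nu_i-Cr_i^\gamma$. Increasing $C_1$, we obtain
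\begin{equation}\label{eq:pinch}
N(8r_i)-N(2r_i)+r_i^\gamma\leq\Theta_{i-3}(y)-\Theta_i(y).
\end{equation}

\section{Cone Splitting and the Mean Flatness}\label{sec:cone}

In this section we consider pairs $(x,i)$ with $x\in F$ and
\begin{equation}\tag{$\star$}\label{eq:star}
\sigma(x)\leq4r_i^{\alpha/2}.
\end{equation}
Let $i$ be large and $y\in F\cap B_{r_i}(x)$. By Lemma \ref{lem:lip}(a), $\sigma(y)\leq r_l^{\alpha/4}$ for all $l\leq3i/2$, so Proposition \ref{prop:freq} applies in full at these indices. Together with Lemma \ref{lem:consist}, it gives $\delta_i(y)\leq C\delta_i(x)\leq Ch_i(x)$. We rescale $B_{r_i}(x)$ to $B_1$ in adapted coordinates at $x$, and write $\hat v$ for the rescaling of $v_{x,i}/h_i(x)$.

\begin{lemma}\label{lem:limit}
Let $(x_k,i_k)$ satisfy \eqref{eq:star} with $i_k\to\infty$. A subsequence of $\hat v_k$ converges uniformly to an even thin solution $v\not\equiv0$. If the rescaled positions of $y_k\in F\cap B_{r_{i_k}}(x_k)$ converge to $y$, then $y\in T$ and, for each fixed $l\geq-3$,
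\[
\Theta_{i_k+l}(y_k)\to\log_2\frac{\|v\|_{y,2^{1-l}}}{\|v\|_{y,2^{-l}}}\geq\frac32.
\]
In particular, $|v(z)|\leq C|z-y|^{3/2}$ near $y$.
\end{lemma}

\begin{proof}
Compactness follows from (M1), and $\|v\|_{0,1}=1$. We have $y\in T$ because $y_k\in K$. Finitely many applications of Lemma \ref{lem:consist} give $h_{i_k+l}(y_k)/h_{i_k}(x_k)\to\|v\|_{y,2^{-l}}$ for each $l\geq-4$. The lower bound is Proposition \ref{prop:freq}(c), and the decay follows because $|v|$ is subharmonic.
\end{proof}

The next estimate plays the role of the mean flatness bounds in \cite{dmsv,fos,bd}.

\begin{lemma}\label{lem:flat}
If $(x,i)$ satisfies \eqref{eq:star} and $i$ is large, there is an affine $(n-2)$-plane $V_{x,i}$ such that
\[
\dist(y,V_{x,i})^2\leq Cr_i^2\big(\Theta_{i-3}(y)-\Theta_i(y)\big)\qquad\text{for all }y\in F\cap B_{r_i}(x).
\]
\end{lemma}

\begin{proof}
We work in the rescaled picture. Let $\mathcal O=B_4\setminus\overline{B_3}$, and consider the linear map
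\[
\mathcal L:T\times\R\to H^{-1}(\mathcal O),\qquad\mathcal L(e,a)=e\cdot\nabla\hat v+a\hat v.
\]
We claim that its second largest singular value is bounded below. If not, Lemma \ref{lem:limit} gives a limit $v$ for which $\mathcal L$ has rank at most one. By analytic continuation in each half ball, $v$ does not vanish identically on $\mathcal O$. So the kernel is a graph over $T$, and $\nabla_{x'}v=cv$ on $\mathcal O$ for some vector $c$. This identity continues to each half ball. Thus $v=\exp(c\cdot x')\phi(|x_n|)$ with $\phi''=-|c|^2\phi$. The decay of $v$ at $0$ forces $\phi\equiv0$, a contradiction.

Fix $y$, and put $\mathcal W=\Theta_{i-3}(y)-\Theta_i(y)$. Let $v_y$ be the rescaling of $v_{y,i}/h_i(x)$, and let $N_y$ be its frequency at center $y$ and radius $2$. Integrating \eqref{eq:freq} and using \eqref{eq:pinch},
\[
\int_{B_8(y)\setminus B_2(y)}\big((z-y)\cdot\nabla v_y-N_yv_y\big)^2\,dz\leq C\mathcal W.
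\]
This annulus contains $\mathcal O$. Replace $v_y$ by $\hat v$, and $y$ by its projection $\bar y$ to $T$. By Lemma \ref{lem:consist}, this changes the expression being squared by at most $Cr_i^\gamma$ in $H^{-1}(\mathcal O)$. Since $r_i^\gamma\leq\mathcal W$,
\[
\|z\cdot\nabla\hat v-\mathcal L(\bar y,N_y)\|_{H^{-1}(\mathcal O)}^2\leq C\mathcal W.
\]
Project this inequality onto the image of the two top singular directions of $\mathcal L$. It follows that $(\bar y,N_y)$ is within $C\sqrt{\mathcal W}$ of an affine subspace of $T\times\R$ of codimension two, which does not depend on $y$. Its projection to $T$ lies in the required plane.
\end{proof}

\begin{lemma}\label{lem:cone}
Given $\varepsilon_1>0$ and an integer $k\geq1$, there is $\varepsilon_2>0$ such that the following holds for large $i$. Let $(x,i)$ satisfy \eqref{eq:star}, and let $E\subset F\cap B_{r_i}(x)$ with $\Theta_{i-3}\leq M$ on $E$. If
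\[
\{y\in E:\Theta_{i+k}(y)>M-\varepsilon_2\}
\]
is not contained in the $r_{i+k}$-neighborhood of any affine $(n-3)$-plane, then $\Theta_{i+4}\geq M-\varepsilon_1$ on all of $E$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $i\to\infty$ and $\varepsilon_2\to0$. The numbers $M$ are bounded, so we may assume that they converge. Lemma \ref{lem:limit} gives a limit $v$ and affinely independent points $y_0,\dots,y_{n-2}\in T$ at which the frequency equals $M$ for all radii in $[1,8]$. By \eqref{eq:freq} and analytic continuation, $(z-y_a)\cdot\nabla v=Mv$ in each half ball, for every $a$. Hence $v$ is invariant along the $(n-2)$-plane $V\subset T$ through these points, and is $M$-homogeneous about each point of $V$.

Let $y\in T$ be a limit of points violating the conclusion. Then $v$ vanishes to order at least $3/2$ at $y$. If $y\notin V$, invariance and homogeneity show that $v$ has zero Cauchy data on an open subset of $T$, so that $v\equiv0$. Therefore $y\in V$. But then the frequency at $y$ is identically $M$, which contradicts Lemma \ref{lem:limit}.
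\end{proof}

\section{Proof of Theorem \ref{thm:fin}}\label{sec:cover}

We follow the covering scheme of \cite{nv,dmsv}, with an additional stopping rule supplied by Lemma \ref{lem:lip}(b). The packing estimate below is proved in Appendix \ref{app:pack}.

\begin{lemma}\label{lem:pack}
There are $\varepsilon_1>0$ and a dimensional constant $C_P$ such that the following holds for large $i$. Let $E'\subset F\cap B_{r_i}(x)$ be finite. To each $y\in E'$ assign $l(y)>i$ so that the balls $B_{r_{l(y)}/5}(y)$ are disjoint, $(y,l(y)+3)$ satisfies \eqref{eq:star}, and
\[
\Theta_{i-3}(y)-\Theta_{l(y)+3}(y)\leq\varepsilon_1.
\]
Then $\sum_{y\in E'}r_{l(y)}^{n-2}\leq C_Pr_i^{n-2}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Take $\varepsilon_1$ from Lemma \ref{lem:pack}, a large dimensional integer $k$, and $\varepsilon_2$ from Lemma \ref{lem:cone}. Choose $i_*$ so that all the preceding lemmas apply for $i\geq i_*$. Fix $r>0$, and let $\mathcal N(E)$ be the least number of balls of radius $r$ which cover $E$.

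\begin{claim}\label{claim:cover}
For each $M$ there is $\Phi(M)$, independent of $r$, with the following property. If $i\geq i_*$, $r_i\geq r$, $x\in E\subset F\cap B_{r_i}(x)$ and $\Theta_{i-3}\leq M$ on $E$, then $\mathcal N(E)\leq\Phi(M)(r_i/r)^{n-2}$.
\end{claim}

\begin{proof}
If $M<1$, Proposition \ref{prop:freq}(c) forces $\sigma(x)>r_i^{\alpha/2}$, and Lemma \ref{lem:lip}(b) gives the claim. We therefore assume the claim for $M-\varepsilon_2$, and prove it for $M$ by downward induction on $i$.

For $y\in E$, let $l(y)$ be the first index $l\geq i$ at which one of the following holds:
\begin{enumerate}
\item $r_{l+k+3}<r$;
\item $\sigma(y)>r_l^{\alpha/2}$;
\item the set $E_y=\{z\in E\cap B_{r_l}(y):\Theta_{l+k}(z)>M-\varepsilon_2\}$ lies in the $r_{l+k}$-neighborhood of an affine $(n-3)$-plane.
\end{enumerate}
If $l(y)>i$, all three fail at $l(y)-1$. Then $(y,l(y)+3)$ satisfies \eqref{eq:star}, and Lemma \ref{lem:cone} gives $\Theta_{l(y)+3}(y)\geq M-\varepsilon_1$. By Vitali's lemma, $E$ is covered by finitely many balls $B_{r_{l(y)}}(y)$ whose concentric balls of one fifth the radius are disjoint. At most $C(n)$ of them have $l(y)=i$. Hence Lemma \ref{lem:pack} gives
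\[
\sum r_{l(y)}^{n-2}\leq C(n)r_i^{n-2}.
\]

Consider one of these balls, and write $l=l(y)$. In cases (1) and (2) we have $\mathcal N(E\cap B_{r_l}(y))\leq C(n,k)(r_l/r)^{n-2}$, using Lemma \ref{lem:lip}(b) in case (2). Otherwise (3) holds. Cover $E_y$ by $C(n)2^{k(n-3)}$ balls of radius $r_{l+k}$ centered on it, and apply the inductive hypothesis in $i$ to each piece. Cover the rest of $E\cap B_{r_l}(y)$ by $C(n,k)$ balls of radius $r_{l+k+3}$ centered on that set, and apply the claim for $M-\varepsilon_2$. Summing over all the balls,
\[
\mathcal N(E)\leq\Big(C(n)2^{-k}\Phi(M)+C(n,k)\big(1+\Phi(M-\varepsilon_2)\big)\Big)(r_i/r)^{n-2}.
\]
We choose $k$ so that $C(n)2^{-k}\leq1/2$. The induction then closes with $\Phi(M)=2C(n,k)(1+\Phi(M-\varepsilon_2))$.
\end{proof}

Since $\Theta$ is bounded on $F$, Claim \ref{claim:cover} proves the covering estimate for $t\leq r_{i_*}$. Larger $t$ only affect the constant.

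Now let $E=F\cap\Sigma_{n-1}$ and $\lambda=\HH^{n-2}\llcorner E$. The covering estimate gives $\lambda(B_t(x))\leq Ct^{n-2}$, and \eqref{eq:star} holds on $E$ for every index. For each $l\geq i_*$ choose a finite $r_l/2$-net in $E$. Let $a_l(y)$ be the maximum of $r_l^{-2}\dist(y,V_{x,l})^2$ over the points $x$ of this net with $y\in B_{r_l}(x)$. These functions are Borel, and $\sum_la_l\leq C$ on $E$ by Lemma \ref{lem:flat}. For $z\in E$ and $r_l/4<s\leq r_l/2$,
\[
D_\lambda(z,s)\leq Cr_l^{2-n}\int_{B_{r_l}(z)}a_l\,d\lambda.
\]
By Fubini's theorem and the upper bound on $\lambda$,
\[
\int\int_0^{r_{i_*}/2}D_\lambda(z,s)\,\frac{ds}s\,d\lambda(z)\leq C\int\sum_la_l\,d\lambda<\infty.
\]
Theorem \ref{thm:at} shows that $E$ is rectifiable.
\end{proof}

\appendix

\section{Positivity of the Taylor Coefficients}\label{app:pos}

\begin{proof}[Proof of Lemma \ref{lem:pos}]
Put $d=n-1$, which is even, and $a=(d-1)/2$. We may assume $z'=e_1$. For any holomorphic $g$ that is small on $\{|\zeta'|<8\}$, let
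\[
Q=(x'-e_1)\cdot(x'-e_1)+(g(x')-g(e_1))^2,\qquad c_k(g)=\mathcal A_kQ^{-a}.
\]
In terms of rising factorials, $\mathcal A_kF=\Delta^kF(0)/(4^kk!\,(d/2)_k)$. Therefore
\[
c_k(0)=\frac{(a)_k(1/2)_k}{(d/2)_k\,k!}\geq\frac ck.
\]
We will show that $|c_k(g)|\leq C/k$ whenever $|g|\leq\kappa_1(n)$, without assuming that $g$ is real. The Schwarz lemma applied to $\tau\mapsto c_k(\tau g)$ then gives $|c_k(g)-c_k(0)|\leq C\kappa_0/(\kappa_1k)$ when $|g|\leq\kappa_0$, which proves the lemma. The upper bound is a contour estimate of the kind used for transverse multiple points in \cite{pw}.

Write $x'=t(\cos\phi,\omega\sin\phi)$ with $\omega\in S^{d-2}$, and put $p=t\exp(i\phi)$ and $q=t\exp(-i\phi)$. Then $x'=(\frac{p+q}2,\frac{p-q}{2i}\omega)$. Since $d$ is even, the spherical mean can be taken over $0\leq\phi\leq2\pi$ with weight $\sin^{d-2}\phi$. Hence $c_k(g)$ is a dimensional multiple of the mean over $\omega$ of
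\begin{equation}\label{eq:torus}
\oint_{|p|=1/2}\oint_{|q|=1/2}(p-q)^{d-2}Q^{-a}(pq)^{-l-1}\,dp\,dq,\qquad l=k+\frac d2-1.
\end{equation}

Fix $\omega$, and put $X=1-p$ and $Y=1-q$. On the bidisc of radius $6$ we can write $g(x')-g(e_1)=AX+BY$, with $A,B$ holomorphic and $O(\kappa_1)$. Then
\[
Q=XY+(AX+BY)^2=S\Big(X+\frac{B^2}SY\Big)\Big(Y+\frac{A^2}SX\Big),
\]
where $S=\frac12(1+2AB+\sqrt{1+4AB})$. Call the last two factors $1-\tilde p$ and $1-\tilde q$. The map $(p,q)\mapsto(\tilde p,\tilde q)$ fixes $(1,1)$ and is $C^1$-close to the identity. Its inverse is defined on the bidisc of radius $3$ and satisfies
\begin{equation}\label{eq:inv}
|p-\tilde p|+|q-\tilde q|\leq C\kappa_1\varrho,\qquad\varrho:=|1-\tilde p|+|1-\tilde q|.
\end{equation}

In the new variables, the integrand of \eqref{eq:torus} is holomorphic when $\tilde p$ and $\tilde q$ lie in $\{1/4<|w|<3\}\setminus[1,3)$. The image of the torus is close to $\{|\tilde p|=|\tilde q|=1/2\}$, so we may deform it to $\Gamma\times\Gamma$, where $\Gamma$ is the boundary of
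\[
\{|w|<2\}\setminus\Big\{\big|\arg\big(w-1+\tfrac1{2l}\big)\big|\leq\frac\pi4\Big\}.
\]
On $\Gamma$ we have $|1-w|\geq c/l$ and $\log|w|\geq c|1-w|-C/l$. For $\kappa_1$ small, \eqref{eq:inv} gives $|pq|^{-l-1}\leq C\exp(-cl\varrho)$ and $|p-q|\leq C\varrho$ on $\Gamma\times\Gamma$. So \eqref{eq:torus} is bounded by
\[
C\int_\Gamma\int_\Gamma\varrho^{d-2}|1-\tilde p|^{-a}|1-\tilde q|^{-a}\exp(-cl\varrho)\,|d\tilde p|\,|d\tilde q|\leq Cl^{2a-d}=\frac Cl.\qedhere
\]
\end{proof}

\section{The Packing Estimate}\label{app:pack}

\begin{proof}[Proof of Lemma \ref{lem:pack}]
We use the induction on scales of \cite{nv,dmsv}. Write $s_y=r_{l(y)}$ and $\lambda_t=\sum_{s_y\leq t}s_y^{n-2}\delta_y$. We prove that
\begin{equation}\label{eq:packind}
\lambda_t(B_t(z))\leq C_Rt^{n-2}\qquad\text{for all }z\text{ and all dyadic }t\leq r_i/4.
\end{equation}
This is trivial for $t<\min s_y$. Suppose that it holds for dyadic radii at most $t/2$. Covering by smaller balls, and using disjointness to count the centers with $s_y$ comparable to $\tau$, we get
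\begin{equation}\label{eq:crude}
\lambda_{10\tau}(B_{3\tau}(z))\leq C(n)\tau^{n-2}\qquad\text{for all }z\text{ and }\tau\leq4t.
\end{equation}

Let $\lambda$ be the restriction of $\lambda_t$ to a ball of radius $t$. Let $z\in\operatorname{supp}\lambda$ and $s\leq r_l<2s$, with $l\geq i$. If $B_s(z)$ contains no other center, then $D_\lambda(z,s)=0$. Otherwise, disjointness shows that every center $y\in B_s(z)$, including $z$, has $s_y\leq5r_l$, and so $l\leq l(y)+3$. In that case Lemma \ref{lem:flat} gives
\[
D_\lambda(z,s)\leq Cr_l^{2-n}\int_{B_{r_l}(z)}(\Theta_{l-3}-\Theta_l)\,d\lambda_{5r_l}.
\]
For each $y$, the sum of $\Theta_{l-3}(y)-\Theta_l(y)$ over $i\leq l\leq l(y)+3$ is at most $3\varepsilon_1$. Fubini's theorem and two applications of \eqref{eq:crude} give, for every ball $B_\tau(\xi)$ with $\tau\leq2t$,
\[
\int_{B_\tau(\xi)}\int_0^\tau D_\lambda(z,s)\,\frac{ds}s\,d\lambda(z)\leq C\varepsilon_1\lambda_{10\tau}(B_{3\tau}(\xi))\leq C\varepsilon_1\tau^{n-2}.
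\]
For $\varepsilon_1$ small, Theorem \ref{thm:nv} proves \eqref{eq:packind} at radius $t$. Finally, \eqref{eq:crude} with $\tau=r_i$ gives the lemma.
\end{proof}

\begin{thebibliography}{DMSV}

\bibitem[ARRV]{arrv} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems 25 (2009), 123004.

\bibitem[AT]{at} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).

\bibitem[BD]{bd} C. Breiner and B. K. Dees, \emph{Rectifiability of the singular strata for harmonic maps to Euclidean buildings}, arXiv:2502.14049.

\bibitem[C77]{c77} L. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977).

\bibitem[C98]{c98} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

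\bibitem[CSV]{csv} M. Colombo, L. Spolaor and B. Velichkov, \emph{A logarithmic epiperimetric inequality for the obstacle problem}, Geom. Funct. Anal. 28 (2018).

\bibitem[DMSV]{dmsv} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. 93 (2018).

\bibitem[FRS]{frs} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).

\bibitem[FS]{fs} A. Figalli and J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019).

\bibitem[FoS]{fos} M. Focardi and E. Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018).

\bibitem[FrS]{frsa} F. Franceschini and O. Savin, \emph{Solutions to the thin obstacle problem and the 2D frequency conjecture}, preprint.

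\bibitem[FZ]{fz} F. Franceschini and W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.

\bibitem[Hu]{hu} Y. Hu, \emph{Generic regularity for the classical obstacle problem in dimension six}, arXiv:2612.20733.

\bibitem[Kim]{kim} S. Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.

\bibitem[KN]{kn} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem[Mon]{mon} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).

\bibitem[NV]{nv} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

\bibitem[PW]{pw} R. Pemantle and M. C. Wilson, \emph{Analytic combinatorics in several variables}, Cambridge University Press, 2013.

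\bibitem[PSU]{psu} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of free boundaries in obstacle-type problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.

\bibitem[S91]{sak91} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991).

\bibitem[S93]{sak93} M. Sakai, \emph{Regularity of free boundaries in two dimensions}, Ann. Scuola Norm. Sup. Pisa 20 (1993).

\bibitem[Sch]{sch} D. G. Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa 4 (1977).

\bibitem[W]{weiss} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\end{thebibliography}

\end{document}
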